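# The rational homotopy groups of diffeomorphisms of even-dimensional discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every even $d\ge 6$ we determine the rational homotopy groups of $B\mathrm{Diff}_\partial(D^d)$ and $B\mathrm{Top}(d)$ in all degrees. Apart from Pontryagin and Euler classes, they are the homology of Kontsevich's graph complex. In particular, every nonzero graph cohomology class gives a nonzero characteristic class of framed disc bundles.

## 1. Introduction

Throughout, $d=2n\ge 6$. Kupers [Ku] proved that the homotopy groups of $B\mathrm{Diff}_\partial(D^d)$ are finitely generated. We determine their ranks.

Let $\mathrm{GC}$ be Kontsevich's even graph complex over $\mathbb Q$. It is spanned by connected graphs without loop edges, with all valences at least 3 and with an ordering of the edges. Permutations of the edges act by their sign. A graph with $e$ edges and $v$ vertices has degree $(d-1)e-dv$. The differential is the signed sum of edge contractions and has degree $+1$. The complex is finite-dimensional in each degree.

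**Theorem A.** *For all $j\ge1$,*
$$\pi_j(B\mathrm{Diff}_\partial(D^{2n}))\otimes\mathbb Q\;\cong\; H^j(\mathrm{GC})^\vee\oplus\begin{cases}\mathbb Q& j\ge 2n-1,\ j\equiv 2n-1 \pmod 4,\\ 0&\text{otherwise.}\end{cases}$$
*For all $i\ge2$,*
$$\pi_i(B\mathrm{Top}(2n))\otimes\mathbb Q\;\cong\; H^{i-2n-1}(\mathrm{GC})^\vee\oplus\big(\pi_i(BO\times K(\mathbb Z,2n))\otimes \mathbb Q\big).$$

Write $B\mathrm{Diff}^{\rm fr}_\partial(W)$ for the homotopy quotient by $\mathrm{Diff}_\partial(W)$ of the space of framings of $W$ that are fixed near the boundary. Let $M_0$ be the standard component of $B\mathrm{Diff}^{\rm fr}_\partial(D^d)$. Kontsevich [Ko] used configuration space integrals to define a map $H^*(\mathrm{GC})\otimes\mathbb R\to H^*(M_0;\mathbb R)$.

**Theorem B.** *Kontsevich's map is injective, and every nonzero class in its image is nonzero on a bundle over a sphere. The ring $H^*(M_0;\mathbb R)$ is the free graded-commutative algebra on this image and one further class in each positive degree $j\equiv 2n-1\pmod 4$.*

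Both theorems follow from the case $h=0$ of the next result. Put $W_{h,1}=(\#_h S^n\times S^n)\setminus \mathrm{int}\,D^d$. Section 2 defines a complex $\mathrm{GC}(H)$ of connected graphs with legs labelled by a vector space $H$.

**Theorem C.** *Let $h\ge0$, fix any framing of $W_{h,1}$, and put $H_0=H^n(W_{h,1};\mathbb R)$. For all $j\ge2$,*
$$\pi_j(B\mathrm{Diff}^{\rm fr}_\partial(W_{h,1}))\otimes\mathbb R\;\cong\; H^j(\mathrm{GC}(H_0))^\vee\oplus\begin{cases}\mathbb R& j\equiv 2n-1 \pmod 4,\\ 0&\text{otherwise.}\end{cases}$$

Odd dimensions and dimension 4 are not treated here.

### Previous results

Farrell and Hsiang [FH] computed the rational homotopy of $B\mathrm{Diff}_\partial(D^d)$ in the concordance stable range. Weiss [We] discovered the classes that make up the second summand in the first formula of Theorem A.

The best previous computation is due to Kupers and Randal-Williams [KRW3]. They determined the groups outside certain bands of degrees. The first band starts at $4n-9$, and the bands cover all sufficiently large degrees. So for each $n$ only finitely many of the groups were known.

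Watanabe [Wa] proved that the Kontsevich classes of trivalent graphs are nonzero. Botvinnik and Watanabe [BW] realised graphs of excess $2e-3v\le\mu$ by chains when $d\ge2\mu^2+8\mu+10$, and announced injectivity on homology in excess less than $\mu$ for large $d$.

Theorem A is the answer suggested in Randal-Williams's ICM address [RW] by comparison with automorphisms of the rationalised little discs operad [FTW].

### Consequences

Known facts about graph homology now give the following.

* The rank of $\bigoplus_{i\le j}\pi_iB\mathrm{Diff}_\partial(D^d)$ grows faster than exponentially in $j$, by [Bor].
* The weight $\ell$ part of the Grothendieck–Teichmüller Lie algebra embeds in $\pi_{\ell(d-2)-d}(B\mathrm{Diff}_\partial(D^d))\otimes\mathbb Q$, by [Wi].
* For $j\le23$, the group $\pi_jB\mathrm{Diff}_\partial(D^6)$ has rank one for $j=5,6,9,13,14,15,17,21,22,23$ and is finite otherwise, by the table in [FTW].

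### Method

Attach $k$ disjoint copies of $W_{g,1}$ to a disc. By multiple disjunction [GK], the moduli space of the disc is, in a range growing with $k$, the homotopy limit of the moduli spaces of the manifolds obtained by attaching a *nonempty* subset of the copies. This range is independent of $g$. We may therefore take $g$ so large that the stable cohomology theorems of [GRW] apply to every term.

We show that configuration space integrals give real homotopy models of all these terms. The main construction is a class of propagators for which the integrals commute *strictly* with all maps of the cube. The homotopy limit can then be computed with graphs.

Cohomology has real coefficients from now on. For a simplicial set $X$, we write $\Omega^*(X)$ for the algebra of compatible smooth forms on its simplices.

## 2. The graph algebra

Complexes of the following kind appear in [CW, FNW, KRW4].

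Let $W$ be the interior of $W_{g,1}$. Put $H=H^n_c(W)\cong H^n(W)$, placed in degree $n$, with its nondegenerate intersection form. Define $c\in H\otimes H$ by
$$\int_{W\times W}c\wedge \mathrm{pr}_1^*\alpha\wedge \mathrm{pr}_2^*\beta=-\int_W\alpha\wedge\beta\qquad(\alpha,\beta\in H).\tag{1}$$
Up to sign, $c$ is the tensor dual to the form. It is graded symmetric.

For a finite set $V$, take the free graded-commutative algebra on the following generators:

* *edges* $\omega_{vw}=\omega_{wv}$ of degree $d-1$, for $v,w\in V$, where $v=w$ is allowed;
* *legs* $b_v$ of degree $n$, for $v\in V$, depending linearly on $b\in H$.

A monomial is a graph with vertex set $V$. Keep the monomials in which each vertex has valence at least 3, counting legs, and lower their degree by $d|V|$. Take coinvariants for relabelling the vertices and sum over $|V|$. The result $A(H)$ is a graded-commutative algebra under disjoint union, free on the connected graphs.

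Its differential is $\delta=\delta_{\rm cut}+\delta_{\rm con}$. The derivation $\delta_{\rm cut}$ sends $\omega_{vw}$ to $c_{vw}$, the tensor $c$ with its two factors placed as legs at $v$ and $w$. The operator $\delta_{\rm con}$ is the sum, over unordered pairs $v\ne w$, of $\partial/\partial\omega_{vw}$ followed by identifying $v$ with $w$. The odd operators $\partial/\partial\omega_{vw}$ anticommute with each other and with $\delta_{\rm cut}$, so $\delta^2=0$.

Let $\mathrm{GC}(H)$ be the complex of indecomposables of $A(H)$. For $H=0$ it is the direct sum of $\mathrm{GC}\otimes\mathbb R$ and the complex of graphs containing a loop edge. The latter is acyclic [Wi, Proposition 3.4 and its proof].

A graph with $v$ vertices, $e$ edges and $l$ legs has *weight* $w=2e+l-2v$. The differential preserves weight, and the valence condition gives
$$v\le w,\qquad \deg=nw-e\ge\tfrac32w,\qquad l\le w+2\ \text{ if the graph is connected}.\tag{2}$$

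Let $A_{w_0}(H)$ be the subalgebra generated by connected graphs of weight at most $w_0$. It is closed under $\delta$ and agrees with $A(H)$ in degrees at most $w_0$. The differential of a generator has only linear and quadratic terms. Hence $A_{w_0}(H)$ is the Chevalley–Eilenberg algebra of a finite-dimensional, positively graded dg Lie algebra. An orthogonal projection $H\oplus H'\to H$ preserves $c$, so it induces a map of these dg algebras.

Let $P$ be a partition of $\{1,\dots,r\}$ without singletons. Define $\gamma_P\colon H^{\otimes r}\to A(H)$ as a product over the blocks of $P$. A block of size two contributes the intersection pairing. A larger block contributes the one-vertex graph with those legs and no edges.

**Lemma 2.1** (compare [FNW, KRW4]). *Fix $q$ and $r$. Let $\Gamma$ be a group of isometries of $H$ whose Zariski closure contains the identity component of the isometry group. For large $g$, the $\gamma_P$ form a basis of $\mathrm{Hom}_\Gamma(H^{\otimes r},H^*(A(H)))$ in degrees at most $q$.*

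*Proof.* The representations involved are semisimple, so we may take invariants before cohomology. By (2), only finitely many weights matter, so the number of legs is bounded. For large $g$, the invariants in the relevant tensor powers of $H$ have the perfect matchings as a basis.

Thus $\mathrm{Hom}_\Gamma(H^{\otimes r},A(H))$ is a complex of graphs with odd edges $\omega_{vw}$, algebraically independent even edges $c_{vw}$, and labels $1,\dots,r$. Each label is attached to a vertex or paired with another label.

Filter by the number of vertices. For a fixed vertex set and a fixed attachment of the labels, $\delta_{\rm cut}$ is the Koszul differential on $\Lambda[\omega_{vw}]\otimes\mathbb R[c_{vw}]$. It preserves every valence, and its cohomology is spanned by $1$. So the subcomplex of graphs with no edges of either kind includes by a quasi-isomorphism. This subcomplex has zero differential and basis $\{\gamma_P\}$. ∎

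## 3. Cohomology in large genus

This section follows the method of [KRW1, KRW3].

Fix $h$. Give $W_{g,1}$ a framing that is standard (admissible in the sense of [GRW]) on all but $h$ of its summands. Let $M$ be the corresponding component of $B\mathrm{Diff}^{\rm fr}_\partial(W_{g,1})$, and let $E\to M$ be the universal bundle with fibre the interior $W$. Let $\Gamma$ be the image of $\pi_1M$ in $GL(H)$, and let $T\to M$ be the associated $\Gamma$-covering. We use three known results.

**(F1)** *For each $s\ge0$, the fibrewise ordered configuration space $\mathrm{Conf}_s(E)$ is rationally acyclic in a range of degrees tending to infinity with $g$.*

Indeed, it is a component of the moduli space of framings of $W_{g,1}$ with $s$ discs removed. By [GRW], its homology in such a range is that of $\Omega^\infty_0\mathbb S^{-d}$.

**(F2)** *For large $g$, the group $\Gamma$ has finite index in $Sp_{2g}(\mathbb Z)$ or $O_{g,g}(\mathbb Z)$, the space $T$ is nilpotent, and each $H^q(T)$ is a finite-dimensional algebraic representation of $\Gamma$.* See [Ku], [KRW2, §8] and [KRW5].

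**(F3)** *There are classes $x_i\in H^i(\Gamma;\mathbb Q)$, one for each $i>0$ with $i\equiv2n\pmod4$, compatible with stabilisation. For algebraic representations $U$, the map $\mathbb R[x_i]\otimes U^\Gamma\to H^*(\Gamma;U)$ is an isomorphism in a range tending to infinity with $g$.* This is Borel's theorem [B]; see [KRW1, §2].

The stable range in Lemma 3.2 below depends on the tensor power. We therefore need a uniform version of (F2).

**Lemma 3.1.** *For each $q$ there is an $r(q)$, independent of $g$, such that each irreducible summand of $H^q(T)$ occurs in some $H^{\otimes r}$ with $r\le r(q)$.*

*Proof.* Say that a representation has *height* at most $r$ if it has a finite filtration by subquotients of tensor powers $H^{\otimes s}$ with $s\le r$. This property passes to subquotients, extensions and duals. Heights add under tensor products. Call a representation *bounded* if its height is bounded independently of $g$.

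We go through the proof of algebraicity in [KRW2], which establishes the equivariance of the spectral sequences used below. All groups are tensored with $\mathbb R$.

(i) Let $\partial_s\subset W_{g,1}^s$ consist of the tuples with two equal entries or with an entry in a fixed half of the boundary. Filtering by diagonals shows that $H^*(W_{g,1}^s,\partial_s)$ and $H^*(\mathrm{Conf}_sW)$ have height at most $s$. Since $\mathrm{Conf}_sW$ is simply connected, its $i$th homotopy group is filtered by subquotients of tensor products of at most $i$ homology groups. So this group is bounded. The same follows for $\pi_iF_s$, where $F_s$ is the total homotopy fibre of the cube of configuration spaces of subsets of $\{1,\dots,s\}$.

(ii) Consider the embedding calculus tower for the self-embeddings of $W_{g,1}$ fixing half of the boundary [Ku, §3]. The homotopy groups of its first stage are built from $H\otimes\pi_*W$ and $H\otimes \pi_*O(d)$. Those of its $s$th layer are computed by a spectral sequence from
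$$\big(H^p(W_{g,1}^s,\partial_s)\otimes\pi_{i+p}F_s\big)^{\Sigma_s},\qquad p\le ds.$$
The connectivity estimate for the tower depends only on $n$. Hence the number of layers contributing to $\pi_i$ is independent of $g$, and the higher homotopy groups of the embedding space are bounded.

(iii) In the Weiss fibre sequence [Ku, §4], the mapping class group acts trivially on $\pi_*\mathrm{Diff}_\partial(D^d)$. The homotopy groups of the space of framings have height at most 1. Thus $\pi_iT$ is bounded for $i\ge2$.

The group $\pi_1T$ is built from a quotient of $\pi_1$ of the space of framings and a subgroup of the Torelli group. By [Kr], the Torelli group is, up to finite groups, abelian of height at most 1. Since $T$ is nilpotent, its Postnikov tower now shows that $H^q(T)$ is bounded. It is semisimple by (F2). ∎

Over $T$, each $b\in H$ extends uniquely to a class $\tilde b$ on the universal bundle with fibrewise compact support. Put
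$$\kappa(b_1,\dots,b_s)=\int_W\tilde b_1\cdots\tilde b_s\in H^{ns-d}(T).$$
Define $\kappa_P\colon H^{\otimes r}\to H^*(T)$ as the product of these classes over the blocks of $P$.

**Lemma 3.2.** *Fix $q$ and $r$. For large $g$, the space $H^*(M;(H^{\otimes r})^\vee)$ has a basis in degrees at most $q$ indexed by the partitions $P$ without singletons. The basis element of $P$ pulls back to $\pm\kappa_P$ on $T$.*

*Proof.* For an arbitrary partition $P$, let $\Delta_P$ be the class of the corresponding diagonal in the fibre product $E^r$. Stratify $E^r$ by diagonals. The strata are the spaces $\mathrm{Conf}_{|P|}(E)$, with oriented normal bundles of even rank $d(r-|P|)$. By (F1) and the Gysin sequences, the $\Delta_P$ form a basis of $H^*(E^r)$ in a range tending to infinity with $g$.

The bundle $E$ has a section, and the reduced cohomology of its fibre lies in degree $n$. So the projection
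$$H^{*+nr}(E^r)\longrightarrow H^*(M;(H^{\otimes r})^\vee)$$
is onto, and its kernel is spanned by the pullbacks along the projections $E^r\to E^{r-1}$. These span the same space as the $\Delta_P$ for which $P$ has a singleton. The remaining $\Delta_P$ give a basis of the quotient.

Over $T$, the projection is computed by integrating against $\tilde b_1\times\dots\times\tilde b_r$. This sends $\Delta_P$ to $\pm\kappa_P$. ∎

Fix $q$. The classes $x_i$ with $i\le q+2$ give a map $B\Gamma\to K=\prod K(\mathbb Q,i)$. For large $g$ its restriction to $M$ is nullhomotopic, by (F1). Choose a nullhomotopy. Comparing it with the canonical nullhomotopy on $T$ gives a map $T\to\Omega K$, and hence classes
$$\sigma_j\in H^j(T),\qquad 0<j\le q+1,\quad j\equiv2n-1\pmod 4.$$
A nullhomotopy chosen in a larger genus restricts to one on $M$. So we may take the $\sigma_j$ to be restricted from a larger genus.

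**Proposition 3.3.** *Fix $w_0>q$ and let $g$ be large. Let $I\colon A_{w_0}(H)\to\Omega^*(T)$ be a $\Gamma$-equivariant map of dg algebras that sends the edgeless one-vertex graphs to representatives of the classes $\kappa(b_1,\dots,b_s)$. Then*
$$H^*(A_{w_0}(H))\otimes\Lambda[\sigma_j]\longrightarrow H^*(T)$$
*is an isomorphism in degrees at most $q$.*

*Proof.* Let $F$ and $M'$ be the homotopy fibres of $B\Gamma\to K$ and $M\to K$. For algebraic $U$, (F3) identifies the Serre spectral sequence of $\Omega K\to F\to B\Gamma$ with a Koszul complex. Thus $H^*(F;U)$ is $U^\Gamma$ in degree $0$ and vanishes in degrees $1,\dots,q+1$.

By (F2), the spectral sequence of $T\to M'\to F$ then gives $H^*(M';U)\cong(H^*(T)\otimes U)^\Gamma$ in degrees at most $q$. The nullhomotopy identifies $M'$ with $M\times\Omega K$. So the $\sigma_j$ are invariant, and in these degrees
$$H^*(M;U)\otimes\Lambda[\sigma_j]\cong(H^*(T)\otimes U)^\Gamma .$$

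By Lemmas 2.1 and 3.2, the map in the statement becomes an isomorphism after applying $\mathrm{Hom}_\Gamma(H^{\otimes r},-)$, for each fixed $r$ and large $g$. By (2) and Lemma 3.1, finitely many values of $r$, independent of $g$, detect all irreducible summands of both sides. ∎

## 4. A cube of manifolds with propagators

### 4.1. The manifolds

Fix a framed $W_{h,1}$ and integers $k\ge2$, $g$ and $w_0$. Write $[k]=\{1,\dots,k\}$ and $\lambda=w_0+4$. Write points of $\mathbb R^d$ as $x=(z,u)\in\mathbb R^2\times\mathbb R^{d-2}$.

Choose distinct unit vectors $\zeta_1,\dots,\zeta_k\in\mathbb R^2$. Choose $R$ so large that the *caps*
$$\{|x|\le R,\ \langle z,\zeta_j\rangle\ge R-\lambda\},\qquad j\in[k],$$
are disjoint from each other and from the unit ball. For $S\subset[k]$, let $D_S$ be the open ball of radius $R$ with the caps $j\notin S$ removed. This set is convex. Let $D_S^+$ be its open 2-neighbourhood.

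Let $B_0$ and $B_j$ be the balls of radius $1/3$ about $0$ and $((R-1)\zeta_j,0)$. Form $N$ from $\mathbb R^d$ by replacing $B_0$ with $W_0=W_{h,1}$ and each $B_j$ with a copy $W_j$ of $W_{g,1}$. Choose a smooth map $p_0\colon N\to\mathbb R^d$ that is the identity outside compact cores of the $W_j$. We require it to send each core into the smaller concentric ball that the core replaces.

Put $N_S=p_0^{-1}(D_S)$ and $N_S^+=p_0^{-1}(D_S^+)$. Both are diffeomorphic to the interior of $W_{h+g|S|,1}$. Put
$$H_j=H^n_c(\mathrm{int}\,W_j),\qquad H_S=H_0\oplus\bigoplus_{j\in S}H_j,\qquad H=H_{[k]}.$$

Choose an oriented framing $\tau_0$ of $N$ that is the given one on $W_0$ and is standard on the summands of the other $W_j$. This is possible because $N$ is homotopy equivalent to the wedge of the $W_j$. Choose a linear map $a_0\colon H\to\Omega^n(N)$ that represents each class in $H_j$ by a closed form with compact support in $\mathrm{int}\,W_j$.

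Finally, define
$$\rho_S(x)=\max\Big(|z|-R,\ |u|-R,\ \max_{j\notin S}\big(\langle z,\zeta_j\rangle-R+\lambda\big)\Big)-2 .$$
This function is proper and 1-Lipschitz. It is at most $0$ on $D_S^+$, and it exceeds $w_0$ on $B_j$ for $j\in[k]\setminus S$.

### 4.2. A modified Gauss map

Let $\chi\colon\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\Phi(x,x')=\Big(z-z',\ \chi(|z-z'|^2)\big(\chi(|u'|^2-|u|^2)\,u-\chi(|u|^2-|u'|^2)\,u'\big)\Big).$$
This map is antisymmetric and equals $x-x'$ near the diagonal.

We have $\langle\Phi(x,x'),x-x'\rangle>0$ for $x\ne x'$. To see this, assume $|u|\ge|u'|$. The inner bracket is then $u-tu'$ with $t\in[0,1]$, and
$$\langle u-tu',u-u'\rangle\ge\tfrac12|u-u'|^2.\tag{3}$$

If $\rho_S(x)>\rho_S(x')+1$, then $|z-z'|>1$ or $|u|>|u'|+1$. Hence, for every $S$:

$(*)$ *On the open set where $\rho_S(x)>\rho_S(x')+1$, the map $\Phi$ depends only on $x$ and $z'$.*

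Let $\mathrm{vol}$ be the rotation-invariant form of total volume $1$ on $S^{d-1}$. It is invariant under the antipodal map because $d$ is even. Put $\omega_*=(\Phi/|\Phi|)^*\mathrm{vol}$.

### 4.3. Propagators

Let $C_V(N)$ be the Fulton–MacPherson space of configurations labelled by $V$. Only collisions are resolved, so the map $C_V(N)\to N^V$ is proper. The boundary of $C_2(N)$ is the tangent sphere bundle of $N$.

Let $\Delta$ be a simplex and $\tau$ a smooth $\Delta$-family of oriented framings of $N$. We also write $\tau$ for the induced map $\Delta\times\partial C_2(N)\to S^{d-1}$. Let $a$ be a linear map from $H$ to closed $n$-forms on $\Delta\times N$.

A *propagator* for $(\tau,a)$ is a $(d-1)$-form $\omega$ on $\Delta\times C_2(N)$, invariant under exchanging the two points, such that
$$d\omega=a(c),\qquad \omega|_{\Delta\times\partial C_2(N)}=\tau^*\mathrm{vol}+\eta\tag{4}$$
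for some form $\eta$ on $\Delta\times N$. It follows that $d\eta$ is the restriction of $a(c)$ to the diagonal.

**Lemma 4.1.** *Let $U\subset N$ be one of the sets $\mathrm{int}\,W_j$ or $N_S^+$, and let $H_U\subset H$ be the corresponding summand. Suppose that $a(H_U)$ has compact support in $\Delta\times U$ and induces an isometry $H_U\to H^n_c(U)$. Suppose also that $a(H_U^\perp)$ vanishes on $\Delta\times U$. Then a propagator given compatibly over $\partial\Delta$ and outside a compact subset of $\Delta\times C_2(U)$ extends over $\Delta\times C_2(U)$, after enlarging that compact subset.*

*Proof.* Let $\mathcal K$ be the complex of compactly supported forms on $C_2(U)$ whose boundary restriction is pulled back from $U$. The pullback $\Omega_c^*(U\times U)\to\mathcal K$ is a quasi-isomorphism. Indeed, both complexes map onto $\Omega^*_c(U)$, and both kernels compute $H_c^*(\mathrm{Conf}_2U)$. Thus $H^i(\mathcal K)=0$ for $i<d$, and $H^d(\mathcal K)=H^n_c(U)^{\otimes2}$.

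Using a partition of unity, extend the given data to a symmetric form $\omega'$ satisfying the boundary condition in (4). Then $d\omega'-a(c)$ is a cocycle in the version of $\mathcal K$ over $(\Delta,\partial\Delta)$. Its class lies in $H^{d-\dim\Delta}(\mathcal K)$, which is zero if $\dim\Delta>0$.

If $\dim \Delta=0$, the class is detected by integration against $\mathrm{pr}_1^*\alpha\wedge \mathrm{pr}_2^*\beta$, for closed compactly supported $n$-forms $\alpha$ and $\beta$. By Stokes' theorem, $d\omega'$ gives $-\int\alpha\wedge\beta$. By (1), so does $a(c)$.

In all cases the class vanishes. Subtract a symmetric primitive from $\omega'$. ∎

**Lemma 4.2.** *There is a propagator $\omega_0$ for $(\tau_0,a_0)$ that equals $(p_0\times p_0)^*\omega_*$ wherever $|p_0(x)-p_0(y)|>1$.*

*Proof.* The closed form $(p_0\times p_0)^*\omega_*$ is defined unless both points lie in the same core. Outside the cores, its boundary value and $\tau_0^*\mathrm{vol}$ are closed forms with fibre integral $1$ on a trivial sphere bundle. By the Künneth theorem they differ by the sum of a pulled-back form and an exact form $d\xi$. We may take $\xi$ to be antipodally invariant.

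Cut $\xi$ off near the cores, extend it symmetrically to a thin neighbourhood of $\partial C_2(N)$, and correct $(p_0\times p_0)^*\omega_*$ by its differential. This gives a propagator outside a compact subset of $\bigsqcup_jC_2(\mathrm{int}\,W_j)$. Now apply Lemma 4.1 to each $\mathrm{int}\,W_j$. ∎

### 4.4. The moduli spaces

An *$S$-structure* over $\Delta$ is a tuple $(\tau,p,a,\omega)$ satisfying the following conditions.

1. The family of framings $\tau$ equals $\tau_0$ outside a compact subset of $N_S$.
2. The smooth map $p\colon\Delta\times N\to\mathbb R^d$ equals $p_0$ outside a compact subset of $N_S$, and it sends $\Delta\times N_S$ into $D_S$.
3. The map $a$ equals $a_0$ on $H_S^\perp$. On $H_S$ it takes values in closed forms with compact support in $\Delta\times N_S$, and it induces an isometry $H_S\to H^n_c(N_S)$.
4. The form $\omega$ is a propagator for $(\tau,a)$. Outside a compact subset of $\Delta\times C_2(N_S^+)$ it equals the *background form*
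$$\begin{cases}\omega_0&\text{where } x,y\notin\overline{N_S},\\ (p\times p)^*\omega_*&\text{where } |p(x)-p(y)|>1.\end{cases}$$

The two formulas in condition 4 agree on their overlap, by Lemma 4.2. Together they define a propagator outside a compact subset of $\Delta\times C_2(N_S^+)$.

Let $\mathcal P_S$ be the simplicial set of $S$-structures. Let $\mathcal D_S$ be the simplicial group of smooth families of diffeomorphisms with compact support in $N_S$. It acts on $\mathcal P_S$ by pullback.

For $S\subset S'$, every $S$-structure is an $S'$-structure. So the Borel constructions $\mathcal P_S/\!/\mathcal D_S$ form a strictly commuting cube, pointed by $(\tau_0,p_0,a_0,\omega_0)$. Let $T_S$ be the component of the base point. Let $\mathrm{Fr}_S$ be the simplicial set of framings as in condition 1.

**Lemma 4.3.** *The map $\mathcal P_S\to\mathrm{Fr}_S\times\mathrm{Isom}(H_S,H^n_c(N_S))$ is a trivial Kan fibration, where the second factor is discrete.*

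*Proof.* We extend $p$, $a$ and $\omega$ in turn from $\partial\Delta^m$ to $\Delta^m$. The map $p$ extends because $D_S$ is open and convex.

For $m=0$, choose forms $a$ representing the given isometry. For $m\ge1$, the obstruction to extending $a$ takes values in $H_c^{n+1-m}(N_S)$. This group vanishes for $m\ge2$. For $m=1$ the obstruction vanishes because the two endpoints induce the same isometry.

Finally, $\omega$ extends by Lemma 4.1 with $U=N_S^+$. ∎

Thus $T_S$ is a model for the covering $T$ of Section 3 associated with the framed manifold $N_S$. Its deck group $\Gamma_S$ acts by precomposing $a$.

## 5. The integrals

Fix an $S$-structure over $\Delta$ and a graph $\gamma\in A(H)$ with vertex set $V$. Make the following substitutions:

* $\omega(x_v,x_w)$ for each edge $\omega_{vw}$ with $v\neq w$;
* $\eta(x_v)$ for each loop $\omega_{vv}$;
* $a(b)(x_v)$ for each leg $b_v$.

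This gives a form $\omega_\gamma$ on $\Delta\times C_V(N)$. Such integrands go back to [Ko], and to [CM, CW] for manifolds with cohomology. The next lemma is the reason for our choice of propagators.

**Lemma 5.1.** *The form $\omega_\gamma$ vanishes wherever $\rho_S(p(x_v))>|V|$ for some $v$.*

*Proof.* By continuity it suffices to consider configurations of distinct points. List $0$ and the positive numbers among the $\rho_S(p(x_v))$ in increasing order. There are at most $|V|$ gaps, so one has length greater than $1$. Take the lowest such gap, and let $O\ne\varnothing$ be the set of vertices above it.

The points $x_v$ with $v\in O$ lie outside $\overline{N_S^+}$. We bound from below the degree of $\omega_\gamma$ in these variables.

* An edge or loop with both ends in $O$ carries $\omega_0$ or its diagonal term $\eta_0$. It has degree exactly $d-1$ in these variables.
* A leg at a vertex of $O$ carries zero or a form $a_0(b)$, which has degree $n$ in these variables.
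* Consider an edge from $v\in O$ to $w\notin O$. It carries $(p\times p)^*\omega_*$, since $\rho_S$ is 1-Lipschitz. By $(*)$, this form depends on the other variables, including $\Delta$, only through a map to $\mathbb R^2$. So each of its terms has degree at least $d-3$ in $x_v$.

Since $d\ge6$, each half-edge or leg at $O$ contributes at least $(d-1)/2$. All valences are at least 3, so the total degree is at least $\frac32(d-1)|O|$. This exceeds $d|O|=\dim N^O$, so the form is zero. ∎

In particular $\omega_\gamma$ has compact support, and we can define
$$I(\gamma)=\int_{C_V(N)}\omega_\gamma\in\Omega^*(\Delta).$$
This is natural in $\Delta$ and invariant under $\mathcal D_S$. It therefore defines a form on $T_S$.

**Proposition 5.2.** *The integrals give $\Gamma_S$-equivariant maps of dg algebras*
$$I_S\colon A_{w_0}(H_S)\longrightarrow\Omega^*(T_S).$$
*For $S\subset S'$ they commute strictly with the projection $H_{S'}\to H_S$ and with restriction along $T_S\to T_{S'}$. They send edgeless one-vertex graphs to representatives of the classes $\kappa$.*

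*Proof.* The map $I\colon A(H)\to\Omega^*(T_S)$ is multiplicative by Fubini's theorem. Since the fibres have even dimension, Stokes' theorem reads
$$dI(\gamma)=\int_{C_V(N)}d\omega_\gamma-\int_{\partial C_V(N)}\omega_\gamma .$$
By (4), the first term is $I(\delta_{\rm cut}\gamma)$.

The boundary has one face for each subset $V'\subset V$ with $|V'|\ge2$. The framing identifies this face with $FM_d(V')\times C_{V/V'}(N)$. Here $FM_d(V')$ compactifies the configurations in $\mathbb R^d$ modulo translation and scaling. By (4), the integrand on this face is a sum of terms of the following kind: a product of standard forms $\mathrm{vol}_{vw}$ on the first factor, times a form on $\Delta\times C_{V/V'}(N)$.

For $d\ge3$ and $|V'|\ge3$, every such product of standard forms integrates to zero over $FM_d(V')$. This is Kontsevich's vanishing lemma [Ko, Lemma 2.1].

For $V'=\{v,w\}$, the first factor is $S^{d-1}$, with boundary orientation opposite to the standard one. Integration over it removes the edge $\omega_{vw}$, and gives zero if that edge is absent. These faces contribute $I(\delta_{\rm con}\gamma)$. So $I$ is a chain map.

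The formula for $I$ does not involve $S$, so it commutes with restriction. Now let $\gamma$ be connected, of weight at most $w_0$, with a leg in $H_j$ for some $j\in[k]\setminus S$. By (2) it has at most $w_0$ vertices. The form on that leg is supported in $W_j$, where $\rho_S\circ p>w_0$. By Lemma 5.1, $I(\gamma)=0$ on $T_S$.

These graphs generate the kernel of $A_{w_0}(H)\to A_{w_0}(H_S)$, so $I$ descends to compatible maps $I_S$. The remaining assertions follow from the definition. ∎

## 6. Descent, and the proof of Theorem C

### 6.1. The geometric cube

**Lemma 6.1.** *The map $T_\varnothing\to\operatorname{holim}_{S\ne\varnothing}T_S$ is an isomorphism on $\pi_i$ for $2\le i\le k(n-2)-d$.*

*Proof.* Let $\overline N$ be the preimage under $p_0$ of the closed ball of radius $R$, and let $Q_j$ be the preimage of the $j$th cap. Each $Q_j$ is obtained from a collar on $Q_j\cap\partial\overline N$ by attaching $n$-handles. By [GK, Theorem B], the cube
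$$S\longmapsto\mathrm{Emb}\Big(\bigsqcup_{j\notin S}Q_j,\ \overline N\Big)$$
of embeddings fixed along $\partial \overline N$ is $(3-d+k(n-2))$-cartesian.

By isotopy extension, $\mathcal D_S$ is the homotopy fibre of the restriction map from $\mathcal D_{[k]}$ to this embedding space. So the total homotopy fibre of the cube $\mathcal D_\bullet$ is the loop space of the total homotopy fibre of the embedding cube.

Similarly, $\mathrm{Fr}_S$ is the homotopy fibre of the restriction map from $\mathrm{Fr}_{[k]}$ to the product, over $j\notin S$, of the spaces of framings of $Q_j$. Since $k\ge2$, the cube $\mathrm{Fr}_\bullet$ has contractible total homotopy fibre.

The fibre sequences $\Omega(\mathrm{Fr}_S/\!/\mathcal D_S)\to\mathcal D_S\to\mathrm{Fr}_S$ now give the assertion for the cube $\mathrm{Fr}_S/\!/\mathcal D_S$. By Lemma 4.3, this cube has the same double loop spaces as $T_\bullet$. ∎

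### 6.2. Real homotopy theory

Let $L$ be a finite-dimensional nilpotent real dg Lie algebra in non-negative homological degrees. Let $\mathrm{MC}(L)$ be the simplicial set of Maurer–Cartan elements of $L\otimes\Omega^*(\Delta^\bullet)$. A map of dg algebras $C^*_{CE}(L)\to\Omega^*(X)$ is the same as a map $X\to\mathrm{MC}(L)$. We use two standard facts.

**(R1)** *The loop space $\Omega\,\mathrm{MC}(L)$ is naturally equivalent to the simplicial real vector space associated with the chain complex $L$.*

Indeed, the contractible simplicial group $\exp(L\otimes\Omega^*(\Delta^\bullet))^0$ acts transitively on $\mathrm{MC}(L)$, by the Poincaré lemma. The logarithm identifies the stabiliser of $0$ with $Z^0(L\otimes\Omega^*(\Delta^\bullet))$. Integration gives an equivalence from this to the Dold–Kan construction on $L$.

**(R2)** *Let $X$ be nilpotent with degreewise finite-dimensional cohomology. If $C^*_{CE}(L)\to\Omega^*(X)$ is an isomorphism on cohomology in degrees at most $m+2$, then $\pi_i(X)\otimes\mathbb R\to H_{i-1}(L)$ is an isomorphism for $2\le i\le m$.* See [Su].

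### 6.3. Proof of Theorem C

Fix $q\ge2$. We prove the theorem for $2\le j\le q$. Choose the parameters in the following order:
$$k=2q+d+10,\qquad w_0=q+k+3,\qquad g\text{ large}.$$
Here $g$ is so large that Proposition 3.3 applies in degrees at most $q+k+2$ to every $T_S$ with $S\neq\varnothing$.

Choose closed forms representing the classes $\sigma_j$ on $T_{[k]}$, and restrict them to all the $T_S$. Let $L_S$ be the dg Lie algebra whose Chevalley–Eilenberg algebra is $A_{w_0}(H_S)\otimes\Lambda[\sigma_j]$. Proposition 5.2 gives a map of pointed cubes $T_S\to\mathrm{MC}(L_S)$. By (R1) we obtain a commutative square
$$\begin{array}{ccc}\pi_j(T_\varnothing)\otimes\mathbb R&\longrightarrow&H_{j-1}(L_\varnothing)\\ \downarrow&&\downarrow\\ \pi_j\big(\operatorname{holim}_{S\ne\varnothing}T_S\big)\otimes\mathbb R&\longrightarrow&H_{j-1}\big(\operatorname{holim}_{S\ne\varnothing}L_S\big).\end{array}$$
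We show that the left, bottom and right maps are isomorphisms for $2\le j\le q$.

*The left map.* This is Lemma 6.1.

*The bottom map.* For $S\ne\varnothing$, Proposition 3.3 and (R2) give $\pi_i(T_S)\otimes\mathbb R\cong H_{i-1}(L_S)$ for $2\le i\le q+k$. The homotopy limit of a punctured $k$-cube is a homotopy pullback formed from one vertex and the homotopy limits of two punctured $(k-1)$-cubes. Apply the five lemma inductively to the Mayer–Vietoris sequences. Each step loses one degree at the top of the range and uses no degree below $2$. After at most $k$ steps we obtain the claim.

*The right map.* As a graded vector space, $L_{[k]}$ splits according to the set $J\subset[k]$ of indices $j$ for which a graph has a leg in $H_j$. The duals of the $\sigma_j$ are assigned $J=\varnothing$. The $J$-summand belongs to $L_S$ exactly when $J\subset S$.

Unless $J=[k]$, the resulting cube of graded vector spaces is constant in some direction, so its total complex is exact. The total homotopy fibre of $L_\bullet$ is therefore quasi-isomorphic to the quotient complex formed by the summand $J=[k]$, shifted down by $k$.

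A connected graph contributing to that summand has at least $k$ legs. By (2), its degree is at least $\frac32(k-2)$. So the homology of the total fibre lies in degrees at least $\frac32(k-2)-1-k=k/2-4$, which exceeds $q$. This proves the claim.

It follows that the top map is an isomorphism. Its source is $\pi_j(B\mathrm{Diff}^{\rm fr}_\partial(W_{h,1}))\otimes\mathbb R$. Since $w_0>q$, its target is $H^j(\mathrm{GC}(H_0))^\vee$, plus a line dual to $\sigma_j$ when $j\equiv2n-1\pmod4$. ∎

## 7. The disc

### Proof of Theorem A

Morlet's theorem (see [KS, Essay V]) identifies the fibre sequence
$$\Omega^dO(d)\to B\mathrm{Diff}^{\rm fr}_\partial(D^d)\to B\mathrm{Diff}_\partial(D^d),$$
on the relevant components, with the $d$-fold looping of $O(d)\to\mathrm{Top}(d)\to\mathrm{Top}(d)/O(d)$.

The rational homotopy of $BSO(d)$ is detected by $p_1,\dots,p_{n-1}$ and the Euler class. These classes extend to $B\mathrm{STop}(d)$. So $O(d)\to\mathrm{Top}(d)$ is injective on rational homotopy groups, and we have exact sequences
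$$0\to\pi_{j+d}(O(d))\otimes\mathbb Q\to\pi_j(M_0)\otimes\mathbb Q\to\pi_j(B\mathrm{Diff}_\partial(D^d))\otimes\mathbb Q\to0 .$$
For $j\ge1$, the first term is $\mathbb Q$ when $j\equiv2n-1\pmod4$ and $j<2n-1$. It is zero otherwise.

Theorem C with $h=0$ now gives the first formula for $j\ge2$, by counting dimensions. For $j=1$ both sides vanish, since $\pi_1B\mathrm{Diff}_\partial(D^d)=\Theta_{d+1}$ is finite. The exact sequence also shows that the formula of Theorem C holds for $h=0$ and $j=1$.

For $i\ge d+2$ we have $\pi_iB\mathrm{Top}(d)\cong\pi_{i-d-1}M_0$, which gives the second formula in these degrees. For $i\le d+1$ the group $\pi_i(\mathrm{Top}(d)/O(d))$ is finite [KS, Essay V]. In those degrees $B\mathrm{Top}(d)$ has the rational homotopy groups of $BO(d)$, which agree with the formula. ∎

### Proof of Theorem B

We first identify our integrals with Kontsevich's. Recall his definition [Ko, Wa]. Extend a framed disc bundle trivially to an $\mathbb R^d$-bundle, and compactify its two-point configuration space along the diagonal and at infinity. The framing and the Gauss map define a map from the fibrewise boundary to $S^{d-1}$. Choose any closed form extending the pullback of $\mathrm{vol}$, place it on the edges, and integrate. The resulting classes are independent of this choice.

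Take $h=0$ and $S=\varnothing$. The set $Z=\{\rho_\varnothing\le w_0\}$ is compact and convex, and it misses $B_1,\dots,B_k$. We may take $p_0$ to be the identity and $\tau_0$ to be the Euclidean framing near $Z$. In Lemma 4.2 we may then take $\xi=0$ near $Z$ and make no correction in $B_0$. Thus $\omega_0=\omega_*$ on pairs of points near $Z$.

We may also restrict to structures with $\eta=0$ on $Z$. Lemma 4.3 remains true for them, because the obstruction groups in Lemma 4.1 become $H_c^{d-m}(\mathrm{Conf}_2\mathbb R^d)=0$.

Choose compactly supported functions $\alpha,\theta\colon\mathbb R^d\to[0,1]$. Take $\alpha=1$ near $Z$, and take $\theta=1$ on a ball about $0$ whose interior contains the support of $\alpha$. Put $f(x)=(1-\alpha(x))x$ and
$$\widehat\Phi(x,x')=\theta(x)\theta(x')\,\Phi(x,x')+\big(1-\theta(x)\theta(x')\big)\big(f(x)-f(x')\big).$$
This map has the following properties.

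* It equals $x-x'$ near the diagonal. By the inequality (3), applied in $\mathbb R^d$, it has positive inner product with $x-x'$ off the diagonal.
* It equals $\Phi$ near $Z\times Z$.
* For $x'$ near $Z$ it equals $\theta(x)\Phi+(1-\theta(x))x$, so it satisfies $(*)$ there.
* For large $x$ it equals $x-f(x')$, so its direction has Kontsevich's boundary values at infinity.

Keep $\omega$ on pairs in $Z$, and extend it over $\mathbb R^d$ using $\widehat\Phi$ in place of $\Phi$ in the background form. The result is a propagator in Kontsevich's sense.

For graphs with at most $w_0$ vertices, the proof of Lemma 5.1 applies to this propagator, because the vertices below the lowest gap lie in $Z$. Both integrands are therefore supported on configurations in $Z$, where they coincide. So $I_\varnothing$ sends each cocycle of $\mathrm{GC}$ of weight at most $w_0$ to its Kontsevich class.

For $H_0=0$ the differential of the graph algebra is linear. The isomorphism of Section 6.3 is then given by evaluating these classes and the $\sigma_j$ on spheres. Since $q$ was arbitrary, evaluation embeds $H^j(\mathrm{GC})\otimes\mathbb R$ in $\mathrm{Hom}(\pi_jM_0,\mathbb R)$ for every $j\ge1$. The cokernel has dimension one if $j\equiv2n-1\pmod4$, and is zero otherwise.

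Finally, $M_0$ is a connected H-space of finite rational type. Its real cohomology is therefore free graded-commutative on any set of classes that evaluates to a basis of the dual of its homotopy groups. ∎
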